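\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{enumerate}
\usepackage{fullpage}
\usepackage[colorlinks=true,citecolor=magenta,linkcolor=magenta]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\newtheorem{setting}[theorem]{Setting}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\ord}{ord}
\newcommand{\PP}{\mathbb P}
\newcommand{\FF}{\mathbb F}
\newcommand{\kk}{\Bbbk}
\newcommand{\mm}{\mathfrak m}
\newcommand{\pp}{\mathfrak p}
\newcommand{\qq}{\mathfrak q}
\newcommand{\ahat}{\widehat{\alpha}}

\begin{document}

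\title{A Sharp Form of Demailly's Inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Demailly's lower bound for the Waldschmidt constant of a finite set of points in projective space has recently become a theorem. We extend it to all homogeneous radical ideals, in every characteristic, and determine exactly when it is attained. Apart from varieties contained in a hyperplane, the extremal varieties are those cut out by uniform hyperplane arrangements. For all other finite sets we prove a strictly better bound, with an optimal constant. As consequences we obtain a conjecture of Bauer and Szemberg characterizing star configurations, and the stable form of a conjecture of Harbourne and Huneke on initial degrees. We also show that the local version of the Harbourne--Huneke Containment is false.
\end{abstract}

\maketitle

\section{Introduction}\label{sec.intro}

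Throughout, $\kk$ is an algebraically closed field of arbitrary characteristic, $N\geqslant 2$, and $R=\kk[x_0,\dots,x_N]$ has homogeneous maximal ideal $\mm$. We write $\alpha(J)$ for the initial degree of a nonzero homogeneous ideal $J$. If $I$ is a homogeneous radical ideal, with symbolic powers $I^{(n)}$, then its \emph{Waldschmidt constant} is
$$\ahat(I)=\lim_{n\to\infty}\frac{\alpha(I^{(n)})}{n}=\inf_{n\geqslant 1}\frac{\alpha(I^{(n)})}{n};$$
see \cite[Lemma 2.3.1]{BoH}. The following lower bound was proposed over $\mathbb C$ by Chudnovsky \cite{Chu} for $m=1$, and by Demailly \cite{Dem} for all $m$.

\begin{conjecture}[Demailly]
If $I$ defines a finite set of points in $\PP^N$, then for every $m\geqslant 1$,
\begin{equation}\tag{D}\label{eq.D}
\ahat(I)\geqslant \frac{\alpha(I^{(m)})+N-1}{m+N-1}.
\end{equation}
\end{conjecture}

The planar case is due to Esnault and Viehweg \cite{EV}. Bisui, Grifo, H\`a and Nguy$\tilde{\text{\^e}}$n \cite[Theorem 2.9]{BGHN} proved \eqref{eq.D} for a general set of at least $(2m+2)^N$ points, and further cases of general and very general points were treated in \cite{BN,BM}. In 2026, H\`a and Sivakumar \cite{HS} used the Frobenius map to prove \eqref{eq.D} for every finite set in characteristic zero. Another proof was given by Dinh and H\`a \cite{DH}, and Pokora and Szemberg \cite{PS} settled the case of positive characteristic.

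Two questions remain. The first is \cite[Question 3.2]{BGHN}: does \eqref{eq.D} hold for every homogeneous radical ideal, with $N$ replaced by the big height $h$? In characteristic zero, Bisui, H\`a and Mahato \cite{BHM} obtained the bound $(\alpha(I^{(m)})+1)/(m+h-1)$ for $h\geqslant 2$, which is the expected one only if $h=2$. The second is when \eqref{eq.D} is an equality, and by how much it can be improved otherwise. A special case is the following conjecture of Bauer and Szemberg \cite[Conjecture 1.1]{BS}.

\begin{conjecture}[Bauer--Szemberg]\label{conj.BS}
Suppose that $I$ defines a finite set $X\subseteq\PP^N$ and that $\alpha(I^{(N)})=\alpha(I)+N-1$. Then $X$ lies in a hyperplane or is a star configuration.
\end{conjecture}

This was proved for $N=2$ by Bocci and Chiantini \cite{BC} and for $N=3$ in \cite{BS}. Analogues for arithmetically Cohen--Macaulay unions of linear spaces of codimension two appear in \cite{Jan,ZHS}.

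In this paper we answer both questions. The extremal varieties turn out to be the following.

\begin{definition}
Let $\ell_1,\dots,\ell_d$ be nonzero linear forms, with repetitions allowed, that span a vector space of dimension at least $h+1$. A \emph{flat} is a linear subspace of $\PP^N$ cut out by some of the $\ell_i$. Suppose that on each flat of codimension $h$ exactly $\mu$ of the $\ell_i$ vanish. Then the union of the flats of codimension $h$ is called a \emph{$\mu$-uniform configuration of codimension $h$}.
\end{definition}

For $\mu=h$ the condition says that any $h+1$ of the forms are linearly independent, so the $h$-uniform configurations are the \emph{linear star configurations}. There are other examples for larger $\mu$. The twelve points of the dual Hesse arrangement are $3$-uniform. The hyperplanes defined over a finite field $\FF_q\subseteq\kk$ give uniform configurations of every codimension.

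\medskip

\noindent\textbf{Theorem \ref{thm.main}.} Let $I$ be the ideal of a reduced subscheme $Z\subseteq\PP^N$, and suppose that $I$ has big height $h\geqslant 2$. For every $m\geqslant 1$,
$$\ahat(I)\geqslant\frac{\alpha(I^{(m)})+h-1}{m+h-1},$$
and the following conditions are equivalent.
\begin{enumerate}[(a)]
\item Equality holds.
\item $\alpha(I^{(m+h-1)})=\alpha(I^{(m)})+h-1$.
\item $Z$ lies in a hyperplane, or is an $(m+h-1)$-uniform configuration of codimension $h$.
\end{enumerate}

\medskip

The case $m=1$, $h=N$ proves Conjecture \ref{conj.BS}. For points we also quantify the strict inequality. If $X$ is a set of $s$ points spanning $\PP^N$, put
$$b(X)=\max_{P\in X}\ \#\{\text{hyperplanes spanned by points of $X$ that do not contain $P$}\}.$$
Note that $1\leqslant b(X)\leqslant\binom{s-1}{N}$.

\medskip

\noindent\textbf{Theorem \ref{thm.gap} and Example \ref{ex.sharp}.} Let $I$ be the ideal of a finite set $X$ spanning $\PP^N$, let $m\geqslant 1$, and let $b=b(X)$. Unless $X$ is an $(m+N-1)$-uniform configuration,
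$$\ahat(I)\geqslant\frac{\alpha(I^{(m)})+N-1-1/b}{m+N-1-1/b}>\frac{\alpha(I^{(m)})+N-1}{m+N-1}.$$
For every $N\geqslant 2$ and $b\geqslant 2$ there are $X$ and $m$ for which the first inequality is an equality.

\medskip

In particular, the improved bound holds for all $m$ when $X$ is a general set of at least $N+2$ points (Corollary \ref{cor.general}).

Our starting point is the idea of H\`a and Sivakumar \cite{HS}: in characteristic $p$, expand a form as $F=\sum x^aF_a^q$ and study the coefficients $F_a$. The inequality in Theorem \ref{thm.main} needs only a modest extension of their argument. The new ingredient, which gives the equality cases and the improved bound, is Lemma \ref{lem.cones}. It says that the degrees of the coefficients can be forced up one unit at a time, by multiplying $F$ by equations of iterated cones with vertices in $Z$. If Demailly's bound is nearly attained, these cones are needed only with small multiplicity. Taking $h-1$ steps then shows that $\ahat(I)$ is computed by a form in $I^{(m+h-1)}$, and taking $h-2$ steps shows that this form is a product of linear forms.

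In Section \ref{sec.HH} we turn to the conjectures of Harbourne and Huneke \cite{HaHu}. We prove their conjectured bound for $\alpha(I^{(rN-N+1)})$ for all $r$ beyond an explicit threshold, and extend it to radical ideals. We then consider the containment
\begin{equation}\tag{HH}\label{eq.HH}
I^{(r(m+h-1))}\subseteq\mm^{r(h-1)}\big(I^{(m)}\big)^r,
\end{equation}
which was asked for in \cite[Question 3.1]{BGHN}, both for homogeneous radical ideals and for radical ideals in regular local rings. The local question has a negative answer.

\medskip

\noindent\textbf{Theorem \ref{thm.local}.} For every $h\geqslant 2$ there is a radical ideal $I$ of pure height $h$ in a regular local ring containing $\kk$ such that $I^{(hr)}\not\subseteq\mm^{r(h-1)}I^r$ for all $r\geqslant 2$.

\medskip

We do not settle the homogeneous question in general; see Remark \ref{rmk.open}.

\section{Demailly's bound and the cases of equality}\label{sec.Demailly}

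In this section we prove Theorems \ref{thm.main} and \ref{thm.gap}. We first fix notation. Let $\Lambda\subseteq\PP^N$ be a nonempty linear subspace with ideal $\pp_\Lambda$, and let $F$ be a nonzero form. We write $\ord_\Lambda F$ for the largest $n$ with $F\in\pp_\Lambda^n$, and set
$$\deg_\Lambda F=\deg F-\ord_\Lambda F.$$
If $\pp_\Lambda=(x_{j+1},\dots,x_N)$, then $\deg_\Lambda F$ is the total degree of $F$ in $x_0,\dots,x_j$. Hence $\deg_\Lambda$ is nonnegative and additive on products. Usually $\Lambda$ will be a point $P$.

For a set of points $A$, let $R^A$ be the subalgebra of $R$ generated by the linear forms vanishing on $A$, and write $R^P$ for $R^{\{P\}}$. A nonzero form $F$ lies in $R^A$ if and only if $\deg_PF=0$ for all $P\in A$. To see this, take a maximal independent subset of $A$ to consist of coordinate points. In particular, every factor of a nonzero form in $R^A$ lies in $R^A$.

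We use the Zariski--Nagata theorem in the following form \cite{EH}: if $I$ is the ideal of a nonempty reduced subscheme $Z\subseteq\PP^N$, then $I^{(n)}=\bigcap_{P\in Z}\pp_P^n$.

The first lemma replaces differentiation in a way that works in every characteristic; compare \cite{PS}.

\begin{lemma}\label{lem.lower}
If $G$ is a nonzero form of positive degree, then there is a nonzero form $G'$ of degree $\deg G-1$ with $\deg_PG'\leqslant\deg_PG$ for every point $P$.
\end{lemma}

\begin{proof}
Let $f$ be an irreducible factor of $G$. Since $\kk$ is perfect, some partial derivative $f'$ of $f$ is nonzero. As $\ord_Pf'\geqslant\ord_Pf-1$, we may take $G'=Gf'/f$.
\end{proof}

The next lemma shows that uniform configurations are extremal. In characteristic zero it is familiar from the theory of power ideals \cite{AP,HR}. We include the usual deletion--restriction argument, which works over any field.

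\begin{lemma}\label{lem.arrangement}
Let $h\geqslant 0$, let $\ell_1,\dots,\ell_d$ be nonzero linear forms on a projective space that span a vector space of dimension at least $h+1$, and let $F=\ell_1\cdots\ell_d$. If $G$ is a nonzero form with $\deg_\Lambda G<\deg_\Lambda F$ for every flat $\Lambda$ of codimension $h$, then $\deg G\leqslant d-h-1$.

Consequently, if $h\geqslant 1$ and the $\ell_i$ define a $\mu$-uniform configuration of codimension $h$ with ideal $I$, then $\alpha(I^{(\mu-h+1)})\geqslant d-h+1$.
\end{lemma}

\begin{proof}
Note that $\deg_\Lambda F$ is the number of $\ell_i$ that do not vanish on $\Lambda$. If $h=0$, then the hypothesis reads $\deg G<d$. Let $h\geqslant 1$. We use induction on $d$, for all $h$ and all ambient spaces at once.

Suppose that $\ell_d$ does not divide $G$, and restrict to the hyperplane $\ell_d=0$. At most $d-1$ of the $\ell_i$ have nonzero restriction, and these restrictions span a space of dimension at least $h$. Each of their flats of codimension $h-1$ is one of the original flats $\Lambda$ of codimension $h$, and restriction does not increase $\deg_\Lambda G$. By induction, $\deg G\leqslant(d-1)-(h-1)-1=d-h-1$.

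Suppose that $\ell_d$ divides $G$. Then $0\leqslant\deg_\Lambda(G/\ell_d)<\deg_\Lambda(F/\ell_d)$ for every flat $\Lambda$ of codimension $h$. So $\ell_1,\dots,\ell_{d-1}$ do not all vanish on such a flat, and therefore they still span a space of dimension at least $h+1$. Induction applied to $G/\ell_d$ gives $\deg G\leqslant d-h-1$.

Finally, a nonzero form $G\in I^{(\mu-h+1)}$ of degree $d-h$ would have $\deg_\Lambda G\leqslant d-\mu-1<\deg_\Lambda F$ for every flat $\Lambda$ of codimension $h$. This is impossible by what we have just shown.
\end{proof}

For the next two lemmas, assume that $\kk$ has characteristic $p>0$ and that $q$ is a power of $p$. Every form $H$ has a unique expansion
$$H=\sum_{a\in\{0,\dots,q-1\}^{N+1}}x^aH_a^q,$$
and the coefficients $H_a$ are homogeneous. For an ideal $J$, with Frobenius power $J^{[q]}$, we have $H\in J^{[q]}$ if and only if all $H_a\in J$. Thus the $H_a$ generate the smallest ideal $J$ with $H\in J^{[q]}$. This ideal is the \emph{Frobenius root} $(H)^{[1/q]}$ of \cite{BMS}. It does not depend on the coordinates, and $(HH')^{[1/q]}\subseteq(H)^{[1/q]}$.

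If $P=[1:0:\dots:0]$, then $\deg_P$ is the degree in $x_0$, and so $q\deg_PH_a\leqslant\deg_PH$ whenever $H_a\neq0$. By independence of coordinates, for every point $P$ and every integer $e$:
\begin{equation}\label{eq.root}
\text{if $\deg_PH<qe$, then $(H)^{[1/q]}$ is generated by forms $G$ with $\deg_PG<e$.}
\end{equation}

We can now prove the key lemma. Its second part is a reformulation of the main idea of \cite{HS}.

\begin{lemma}\label{lem.cones}
Let $X\subseteq\PP^N$ be a nonempty finite set and let $d,e\geqslant 1$. Assume that no nonzero form $G$ of degree at least $d$ satisfies $\deg_PG<e$ for all $P\in X$. Let $F$ be a nonzero form with $\deg_PF<qe$ for all $P\in X$.
\begin{enumerate}[\rm(1)]
\item Let $j\geqslant 0$ and let $C$ be a nonzero form. Suppose that for every $A\subseteq X$ with $|A|\leqslant j$, the form $C$ has a factor $C_A\in R^A$ such that $FC_A\in(\mm^d)^{[q]}$. Then $FC\in(\mm^{d+j})^{[q]}$.
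\item $F\notin(\mm^d)^{[q]}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We use induction on $j$. For $j=0$, take $A=\emptyset$. Let $j\geqslant 1$ and fix $P\in X$. Let $D$ be the product, with multiplicities, of the irreducible factors of $C$ that lie in $R^P$. If $|A|\leqslant j-1$, then $C_{A\cup\{P\}}$ lies in $R^A\cap R^P$, and in particular it divides $D$. So the induction hypothesis applies to $D$, and
$$(FC)^{[1/q]}\subseteq(FD)^{[1/q]}\subseteq\mm^{d+j-1}.$$
Since $\deg_P(FD)=\deg_PF<qe$, it follows from \eqref{eq.root} that $(FD)^{[1/q]}$ is generated by forms with $\deg_P<e$. All of these generators have degree at least $d+j-1$. Hence a nonzero form $G\in(FC)^{[1/q]}$ of degree exactly $d+j-1$ is a $\kk$-linear combination of them, and so $\deg_PG<e$.

The ideal $(FC)^{[1/q]}$ does not depend on $P$, so this holds for all $P\in X$ at once. By assumption there is no such $G$. Therefore $(FC)^{[1/q]}\subseteq\mm^{d+j}$.

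(2) Otherwise, part (1) with $C=1$ gives $F\in(\mm^{d+j})^{[q]}$ for all $j$, and so $F=0$.
\end{proof}

The following lemma detects nonlinear factors. It is a Frobenius version of the fact that an irreducible plane curve of degree $d\geqslant 2$ has an adjoint curve of degree $d-2$.

\begin{lemma}\label{lem.nonlinear}
Let $f$ be an irreducible form of degree $d\geqslant 2$, and let $C$ be a form that is not divisible by $f$. Then $f^{q-1}C\notin(\mm^{d-1})^{[q]}$ for all $q\gg0$.
\end{lemma}

\begin{proof}
Choose a smooth point $P$ of the hypersurface $f=0$ with $C(P)\neq0$. The tangent hyperplane at $P$ is not contained in the hypersurface, so it contains a line through $P$ on which $f$ does not vanish identically. Choose coordinates in which $P=[1:0:\dots:0]$, the tangent hyperplane is $x_2=0$, and the line is $x_2=\dots=x_N=0$. It suffices to prove the assertion after setting $x_3=\dots=x_N=0$. Irreducibility will not be used again.

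Put $x_0=1$, $x_1=x$, $x_2=y$, and work in the local ring $\kk[x,y]_{(x,y)}$. There $C$ is a unit, and $f=u_1y+u_2x^\nu$ with units $u_1,u_2$ and $2\leqslant\nu\leqslant d$. In particular $(f,x)=(x,y)$. Write $q-1=\nu i+j$ with $0\leqslant j<\nu$, and consider the form
$$H=f^{q-1}C\,x_1^jx_2^i.$$
Modulo $f$, the monomial $x^jy^i$ is a unit times $x^{q-1}$. So, modulo $f^q$, the element $H$ is a unit times $f^{q-1}x^{q-1}$. It therefore generates the socle of
$$\kk[x,y]_{(x,y)}/(f^q,x^q)=\kk[x,y]/(x^q,y^q).$$
Hence $H$ involves a monomial $x_0^{a}x_1^{q-1}x_2^{q-1}$. Comparing degrees gives, for $q\gg0$,
$$a=(d-2)(q-1)+\deg C+i+j\leqslant(d-2)q+\deg C+\frac q2+d<(d-1)q.$$
This monomial does not belong to the monomial ideal $(\mm^{d-1})^{[q]}$. So neither $H$ nor its factor $f^{q-1}C$ belongs to that ideal.
\end{proof}

We return to arbitrary characteristic. In order to pass easily from characteristic $p$ to characteristic zero, we phrase the main step in terms of finitely many points and forms.

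\begin{setting}\label{setting}
Fix integers $h\geqslant 2$ and $m,e\geqslant 1$, and put
$$\mu=m+h-1,\qquad t=\mu+e.$$
Let $X\subseteq\PP^N$ be a nonempty finite set with
\begin{equation}\label{eq.initial}
\alpha\Big(\bigcap_{P\in X}\pp_P^m\Big)\geqslant m+e.
\end{equation}
For each $P\in X$, let $Q_P\subseteq\pp_P$ be an ideal generated by $h_P\leqslant h$ forms.

We call a nonzero form $C$ \emph{$j$-admissible} if, for every $A\subseteq X$ with $|A|\leqslant j$, it has a factor $C_A\in R^A$ such that $C_A\in Q_PR_{\pp_P}$ for all $P\in X$ with $h_P=h$.
\end{setting}

\begin{proposition}\label{prop.main}
In Setting \ref{setting}, let $n\geqslant 1$, and let $F$ be a nonzero form of degree $d$ such that $F\in Q_P^nR_{\pp_P}$ for all $P\in X$.
\begin{enumerate}[\rm(1)]
\item We have $d/n\geqslant t/\mu$.
\item Let $C$ be $(h-1)$-admissible, and let $b\geqslant 1$ be an integer with $\deg_PC\leqslant b$ for all $P\in X$. If
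$$\frac dn<\frac{t-1/b}{\mu-1/b},$$
then $\bigcap_{P\in X}\pp_P^\mu$ contains a nonzero form of degree $t$.
\item Let $C$ be $(h-2)$-admissible. If $n=\mu$ and $d=t$, then every irreducible factor of $F$ that does not divide $C$ is linear.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose first that $\kk$ has characteristic $p>0$, and let $q$ be a large power of $p$. We begin with two observations.

First, no nonzero form of degree at least $m+e$ has $\deg_P<e$ for all $P\in X$. Otherwise Lemma \ref{lem.lower} would produce one of degree $m+e-1$. It would vanish to order at least $m$ on $X$, contrary to \eqref{eq.initial}. So Lemma \ref{lem.cones} applies to the pair $(m+e,e)$.

Second, for any form $H$,
\begin{equation}\label{eq.pigeonhole}
H\in Q_P^{q(m+h_P-1)}R_{\pp_P}\ \text{ for all }P\in X\quad\Longrightarrow\quad H\in(\mm^{m+e})^{[q]}.
\end{equation}
Indeed, if $h_P$ nonnegative integers $a_i$ have sum $q(m+h_P-1)$, then $\sum\lfloor a_i/q\rfloor\geqslant m$. Hence $Q_P^{q(m+h_P-1)}\subseteq(Q_P^m)^{[q]}\subseteq(\pp_P^m)^{[q]}$. The last ideal is $\pp_P$-primary, so it contains $H$. Thus $(H)^{[1/q]}\subseteq\bigcap_{P\in X}\pp_P^m\subseteq\mm^{m+e}$.

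Now $F\in\pp_P^n$, so $\deg_PF\leqslant d-n$ for all $P\in X$. We have $d>n$, since otherwise the powers of $F$ would contradict the first observation. Put $\lambda=en/(d-n)$, so that
$$\frac dn=1+\frac e\lambda,\qquad\frac t\mu=1+\frac e\mu,\qquad\frac{t-1/b}{\mu-1/b}=1+\frac e{\mu-1/b}.$$
Let $u$ be the largest integer with $u(d-n)<qe$. Then
$$\deg_PF^u<qe\ \text{ for all }P\in X,\qquad un\geqslant q\lambda-n.$$

(1) If $d/n<t/\mu$, then $\lambda>\mu$, and so $un\geqslant q\mu$ for $q\gg0$. By \eqref{eq.pigeonhole}, $F^u\in(\mm^{m+e})^{[q]}$. This contradicts Lemma \ref{lem.cones}(2).

(2) The hypothesis says that $\lambda>\mu-1/b$. Put $w=\lfloor q/b\rfloor$. For $q\gg0$ we have $un+w\geqslant q\mu$, and hence also $un\geqslant q(\mu-1)$. Let $A\subseteq X$ with $|A|\leqslant h-1$. The form $F^uC_A^w$ satisfies the hypothesis of \eqref{eq.pigeonhole}: use the first inequality when $h_P=h$, and the second when $h_P<h$. So $F^uC_A^w\in(\mm^{m+e})^{[q]}$. Applying Lemma \ref{lem.cones}(1) to $F^u$ and $C^w$, with $j=h-1$, we obtain
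$$F^uC^w\in(\mm^t)^{[q]}.$$
On the other hand, $\deg_P(F^uC^w)<qe+wb\leqslant q(e+1)$ for all $P\in X$. By Lemma \ref{lem.cones}(2), the assumption of that lemma must fail for the pair $(t,e+1)$. So some nonzero form of degree at least $t$ has $\deg_P\leqslant e$ for all $P\in X$. By Lemma \ref{lem.lower}, there is one of degree exactly $t$. It vanishes to order at least $t-e=\mu$ on $X$.

(3) We have $\deg_PF^{q-1}\leqslant(q-1)e<qe$ for all $P\in X$. Let $A\subseteq X$ with $|A|\leqslant h-2$. For $q\geqslant\mu$, the form $F^{q-1}C_A^\mu$ satisfies the hypothesis of \eqref{eq.pigeonhole}, because $(q-1)\mu+\mu=q\mu$ and $(q-1)\mu\geqslant q(\mu-1)$. Lemma \ref{lem.cones}(1) with $j=h-2$ gives
$$F^{q-1}C^\mu\in(\mm^{t-1})^{[q]}.$$
Write $F=fg$, where $f$ is irreducible and does not divide $C$. Multiplying by $g$ gives $f^{q-1}C^\mu g^q\in(\mm^{t-1})^{[q]}$. Hence
$$(f^{q-1}C^\mu)^{[1/q]}\subseteq\mm^{t-1}:g=\mm^{\deg f-1}.$$
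This holds for all $q\gg0$, so $f$ is linear by Lemma \ref{lem.nonlinear}.

It remains to treat characteristic zero. A form $H$ lies in $Q_P^kR_{\pp_P}$ if and only if $UH\in Q_P^k$ for some form $U$ with $U(P)\neq0$. Fix all the integers in the statement, the cardinality of $X$, and the degrees of all forms involved, including the generators of the $Q_P$, the factors $C_A$ and $f$, and the multipliers $U$. Each of (1), (2) and (3) then becomes a first-order sentence in the language of rings, whose variables are the coordinates of the points and the coefficients of the forms. We have proved these sentences for all algebraically closed fields of positive characteristic. By the Lefschetz principle \cite[\S2.2]{Marker}, they hold for all algebraically closed fields of characteristic zero.
\end{proof}

We can now prove the main result. Ideals of big height one are principal, and for them the bound is trivially an equality, so we exclude them.

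\begin{theorem}\label{thm.main}
Let $I$ be the ideal of a nonempty reduced subscheme $Z\subseteq\PP^N$, and suppose that $I$ has big height $h\geqslant 2$. For every $m\geqslant 1$,
\begin{equation}\label{eq.Dh}
\ahat(I)\geqslant\frac{\alpha(I^{(m)})+h-1}{m+h-1},
\end{equation}
and the following conditions are equivalent.
\begin{enumerate}[\rm(a)]
\item Equality holds in \eqref{eq.Dh}.
\item $\alpha(I^{(m+h-1)})=\alpha(I^{(m)})+h-1$.
\item $Z$ lies in a hyperplane, or is an $(m+h-1)$-uniform configuration of codimension $h$.
\end{enumerate}
If they hold and $Z$ spans $\PP^N$, then every form of least degree in $I^{(m+h-1)}$ is a product of linear forms, and these linear forms exhibit $Z$ as a uniform configuration.
\end{theorem}

\begin{proof}
If $Z$ lies in a hyperplane, then $\alpha(I^{(n)})=n$ for all $n$ and everything is clear. Assume that $Z$ spans $\PP^N$, and put
$$e=\alpha(I^{(m)})-m,\qquad\mu=m+h-1,\qquad t=\mu+e=\alpha(I^{(m)})+h-1.$$
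We have $e\geqslant 1$, because a form of degree $m$ in $I^{(m)}$ would lie in $R^Z=\kk$.

We first place ourselves in Setting \ref{setting}; a similar reduction to finitely many points is used in \cite{DH}. The smooth points are dense in $Z$, and the locus where a form has order at least $n$ is closed. So $I^{(n)}$ is the intersection of the $\pp_P^n$ over the smooth points $P$ of $Z$. Each graded piece of $R$ is finite dimensional. Hence there is a nonempty finite set $X$ of smooth points of $Z$ such that
\begin{equation}\label{eq.finite}
\Big(\bigcap_{P\in X}\pp_P^m\Big)_{m+e-1}=0\qquad\text{and}\qquad\Big(\bigcap_{P\in X}\pp_P^\mu\Big)_t=\big(I^{(\mu)}\big)_t.
\end{equation}
For $P\in X$, let $h_P$ be the codimension of $Z$ at $P$. Let $Q_P$ be generated by $h_P$ forms in $I$ that generate $IR_{\pp_P}$. These are part of a regular system of parameters of $R_{\pp_P}$, so $I^{(n)}R_{\pp_P}=Q_P^nR_{\pp_P}$ for all $n$. Thus Proposition \ref{prop.main} applies to every nonzero form in $I^{(n)}$. Part (1) of that proposition proves \eqref{eq.Dh}, and in particular
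\begin{equation}\label{eq.atleast}
\alpha(I^{(\mu)})\geqslant t.
\end{equation}

Next we construct admissible forms. Let $J$ be the intersection of the minimal primes of $I$ of height $h$. Then $JR_{\pp_P}=Q_PR_{\pp_P}$ whenever $h_P=h$. For $A\subseteq X$, the polynomial ring $R^A$ has dimension at least $N+1-|A|$. Its quotient $R^A/(J\cap R^A)$ is a graded subalgebra of $R/J$, so it has dimension at most $N+1-h$. Therefore
\begin{equation}\label{eq.height}
\operatorname{ht}(J\cap R^A)\geqslant h-|A|.
\end{equation}

(a) $\Rightarrow$ (b). By \eqref{eq.height}, for each $A\subseteq X$ with $|A|\leqslant h-1$ there is a nonzero form $C_A\in J\cap R^A$. The product $C$ of these forms is $(h-1)$-admissible. Put $b=\deg C$. Since $t>\mu$,
$$\ahat(I)=\frac t\mu<\frac{t-1/b}{\mu-1/b}.$$
So some nonzero form in some $I^{(n)}$ satisfies the hypothesis of Proposition \ref{prop.main}(2). By \eqref{eq.finite} we get $(I^{(\mu)})_t\neq0$, and (b) follows from \eqref{eq.atleast}.

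(b) $\Rightarrow$ (a). This follows from \eqref{eq.Dh} and $\ahat(I)\leqslant\alpha(I^{(\mu)})/\mu$.

(b) $\Rightarrow$ (c). Let $F\in I^{(\mu)}$ be a nonzero form of degree $t$, and let $f$ be an irreducible factor of $F$. The ideal $(f)\cap R^A$ is either $0$ or $fR^A$. So by \eqref{eq.height}, for each $A\subseteq X$ with $|A|\leqslant h-2$ there is a form in $J\cap R^A$ that is not divisible by $f$. The product of these forms is $(h-2)$-admissible and not divisible by $f$. By Proposition \ref{prop.main}(3), $f$ is linear. Thus $F=\ell_1\cdots\ell_t$ with the $\ell_i$ linear.

A product of linear forms lies in $I^{(n)}$ if and only if at least $n$ of its factors vanish on each irreducible component of $Z$. In particular, at least $\mu$ of the $\ell_i$ vanish on each component. Let $S\subseteq\{1,\dots,t\}$ have $h$ elements. The form $\prod_{i\notin S}\ell_i$ has degree $\alpha(I^{(m)})-1$, so it is not in $I^{(m)}$. Hence there is a component $Y_S$ of $Z$ on which at most $m-1=\mu-h$ of its factors vanish. It follows that
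\begin{equation}\label{eq.YS}
\text{$\ell_i$ vanishes on $Y_S$ for all $i\in S$, and exactly $\mu$ of $\ell_1,\dots,\ell_t$ vanish on $Y_S$.}
\end{equation}

Suppose that the $\ell_i$ span a space of dimension at most $h$. Then we can choose $S$ so that the $\ell_i$ with $i\in S$ span it. All $t>\mu$ forms then vanish on $Y_S$, contrary to \eqref{eq.YS}. So the span has dimension at least $h+1$.

If the $\ell_i$ with $i\in S$ are independent, then $Y_S$ is contained in the flat that they define. It equals that flat, because $Y_S$ has codimension at most $h$. So every flat of codimension $h$ is a component of $Z$, and exactly $\mu$ of the $\ell_i$ vanish on it.

Conversely, let $Y$ be a component of $Z$. The $\ell_i$ that vanish on $Y$ define a flat $\Lambda'\supseteq Y$ of codimension at most $h$, and $\Lambda'$ contains a flat $\Lambda$ of codimension $h$. At least $\mu$ of the $\ell_i$ vanish on $\Lambda'$ and exactly $\mu$ vanish on $\Lambda$, so $\Lambda'=\Lambda$. As $\Lambda$ is a component of $Z$ containing $Y$, we get $Y=\Lambda$. This proves (c), as well as the last assertion of the theorem.

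(c) $\Rightarrow$ (b). Suppose that $\ell_1,\dots,\ell_d$ exhibit $Z$ as a $\mu$-uniform configuration. Their product lies in $I^{(\mu)}$, and $d\leqslant t$ by Lemma \ref{lem.arrangement}. Together with \eqref{eq.atleast}, this gives $\alpha(I^{(\mu)})=d=t$.
\end{proof}

Taking $m=1$ gives Conjecture \ref{conj.BS}, in every codimension and with no Cohen--Macaulay or linearity hypothesis on $Z$.

\begin{corollary}\label{cor.BS}
Let $I$, $Z$ and $h$ be as in Theorem \ref{thm.main}. The following are equivalent:
\begin{enumerate}[\rm(a)]
\item $\ahat(I)=(\alpha(I)+h-1)/h$;
\item $\alpha(I^{(h)})=\alpha(I)+h-1$;
\item $Z$ lies in a hyperplane or is a linear star configuration of codimension $h$.\qed
\end{enumerate}
\end{corollary}

For a finite set there is a natural admissible form, and it makes the strict inequality explicit.

\begin{theorem}\label{thm.gap}
Let $I$ be the ideal of a finite set $X$ spanning $\PP^N$, let $m\geqslant 1$, and let $b=b(X)$. If $X$ is not an $(m+N-1)$-uniform configuration, then
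\begin{equation}\label{eq.gap}
\ahat(I)\geqslant\frac{\alpha(I^{(m)})+N-1-1/b}{m+N-1-1/b}.
\end{equation}
The right hand side is strictly larger than that of \eqref{eq.D}.
\end{theorem}

\begin{proof}
Use Setting \ref{setting} with $h=h_P=N$, $Q_P=\pp_P$ and $e=\alpha(I^{(m)})-m\geqslant 1$. Let $C$ be the product of the equations of all hyperplanes spanned by points of $X$. Then $\deg_PC\leqslant b$ for all $P\in X$.

For $A\subseteq X$ with $|A|\leqslant N-1$, let $C_A\in R^A$ be the product of the equations of those hyperplanes that contain $A$. Since $X$ spans $\PP^N$, each set $A\cup\{P\}$ with $P\in X$ lies in one of them. So $C_A$ vanishes on $X$, and $C$ is $(N-1)$-admissible.

If \eqref{eq.gap} fails, then Proposition \ref{prop.main}(2) gives a nonzero form of degree $t$ in $I^{(\mu)}$. By \eqref{eq.atleast} and Theorem \ref{thm.main}, $X$ is then $\mu$-uniform. The last assertion holds because $t>\mu$.
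\end{proof}

The next corollary applies in particular to general points, and so it strengthens \cite[Theorem 2.9]{BGHN} directly.

\begin{corollary}\label{cor.general}
Let $I$ be the ideal of a set $X$ of $s\geqslant N+2$ points that span $\PP^N$, no three of which are collinear. Then \eqref{eq.gap} holds for every $m\geqslant 1$ with $b=\binom{s-1}{N}$.
\end{corollary}

\begin{proof}
Since $b(X)\leqslant\binom{s-1}N$, it suffices to show that $X$ is not a uniform configuration. Suppose that it is. We may assume that $x_0,\dots,x_N$ are among the defining linear forms. As $s>N+1$, some defining form $\ell$ involves at least two variables, say $x_0$ and $x_1$. Then $x_0$, $x_1$ and $\ell$ cut out three distinct points of $X$ on the line $x_2=\dots=x_N=0$, a contradiction.
\end{proof}

\begin{example}[The constant $1/b$ is optimal]\label{ex.sharp}
Let $N\geqslant 2$ and $b\geqslant 2$. Let $X$ consist of $b+1$ points on the line $L=\{x_2=\dots=x_N=0\}$, together with the $N-1$ coordinate points that are not on $L$. The hyperplanes spanned by points of $X$ are $x_2=0,\dots,x_N=0$, and the $b+1$ hyperplanes $\lambda_i(x_0,x_1)=0$ through the points of $X\cap L$. Hence $b(X)=b$.

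Let $G$ be a nonzero form with $\deg_PG\leqslant e$ for all $P\in X$. Then $G$ has degree at most $e$ in each of $x_2,\dots,x_N$. View $G$ as a polynomial in these variables. A nonzero coefficient is a binary form, say of degree $k$, that vanishes to order at least $k-e$ at $b+1$ points. So $(b+1)(k-e)\leqslant k$, that is, $k\leqslant e+\lfloor e/b\rfloor$. Thus $\deg G\leqslant Ne+\lfloor e/b\rfloor$, and this degree is attained by
$$(\lambda_0\cdots\lambda_b)^{\lfloor e/b\rfloor}\,x_0^{\,e-b\lfloor e/b\rfloor}\,(x_2\cdots x_N)^e.$$
In view of Lemma \ref{lem.lower}, $\alpha(I^{(n)})-n$ is the least $e$ with $(N-1)e+\lfloor e/b\rfloor\geqslant n$. It follows that
$$\ahat(I)=1+\frac1{N-1+1/b}.$$
Take $m=(N-1)(b-2)+1$. Then $\alpha(I^{(m)})-m=b-1$, and the right hand side of \eqref{eq.gap} is
$$1+\frac{b-1}{(N-1)(b-1)+1-1/b}=1+\frac1{N-1+1/b}=\ahat(I).$$
So \eqref{eq.gap} is an equality, while $X$ is not $(m+N-1)$-uniform because \eqref{eq.D} is strict. In particular, $1/b$ cannot be replaced by a positive constant depending only on $N$. The case $b=2$ gives an example with $m=1$.
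\end{example}

\section{Consequences for the Harbourne--Huneke conjectures}\label{sec.HH}

This section concerns two strengthenings of Demailly's bound that originate in \cite{HaHu}. The first is numerical, and the second is the containment \eqref{eq.HH}.

\subsection{Initial degrees}

For the ideal $I$ of a finite set in $\PP^N$, Harbourne and Huneke \cite[Conjecture 4.1.8]{HaHu} conjectured that
$$\alpha(I^{(rN-N+1)})\geqslant r\alpha(I)+(r-1)(N-1)\quad\text{for all }r\geqslant 1.$$
H\`a and Sivakumar \cite{HS} proved this in large characteristic $p$ when $r$ is a power of $p$. As observed in \cite[Remark 4.1.9]{HaHu}, the conjecture holds for $r\gg0$ whenever Chudnovsky's inequality is strict. Our classification lets us handle all the remaining cases.

\begin{theorem}\label{thm.stable}
Let $I$ and $h$ be as in Theorem \ref{thm.main}, and let $m\geqslant 1$. For all $r\gg0$,
$$\alpha\big(I^{(r(m+h-1)-h+1)}\big)\geqslant r\,\alpha(I^{(m)})+(r-1)(h-1).$$
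If $I$ defines a finite set $X$ spanning $\PP^N$, then this holds for all $m\geqslant 1$ and all $r\geqslant(N-1)\,b(X)$.
\end{theorem}

\begin{proof}
Keep the notation $e$, $\mu$, $t$ from the proof of Theorem \ref{thm.main}, and put $n=r\mu-h+1$. We must show that $\alpha(I^{(n)})\geqslant rt-h+1=n+re$. If $Z$ lies in a hyperplane, then $e=0$ and this is clear.

If $Z$ is $\mu$-uniform, then it is defined by $t$ linear forms, by the last step in the proof of Theorem \ref{thm.main}. Repeating each form $r$ times exhibits $Z$ as $r\mu$-uniform. Lemma \ref{lem.arrangement} then gives the assertion for every $r\geqslant 1$.

In all other cases, Theorem \ref{thm.main} gives $\ahat(I)\geqslant1+e/(\mu-\gamma)$ for some $0<\gamma\leqslant1$. For a finite set we may take $\gamma=1/b(X)$, by Theorem \ref{thm.gap}. If $r\geqslant(h-1)/\gamma$, then $n\geqslant r(\mu-\gamma)$, and so $\alpha(I^{(n)})\geqslant n\,\ahat(I)\geqslant n+re$.
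\end{proof}

\subsection{The containment}

The following question is \cite[Question 3.1]{BGHN}. It extends \cite[Question 4.2.3]{HaHu} and \cite[Conjecture 2.9]{CEHH}.

\begin{question}\label{q.HH}
Does \eqref{eq.HH} hold for all $m,r\geqslant 1$ when $I$ is a radical ideal of big height $h$ that is
\begin{enumerate}[(i)]
\item homogeneous in a standard graded polynomial ring, or
\item an ideal of a regular local ring with maximal ideal $\mm$?
\end{enumerate}
\end{question}

In case (i), the answer is yes for squarefree monomial ideals \cite{CEHH}, for star configurations and generic determinantal ideals \cite{BGHN}, for general points when $m=1$ \cite{Mal}, and for $h=2$ in characteristic zero \cite[Theorem 1.5]{BHM}. Our bounds give a further class, by the degree comparison used in \cite{HaHu}.

\begin{corollary}\label{cor.equi}
Let $I$ and $h$ be as in Theorem \ref{thm.main}.
\begin{enumerate}[\rm(1)]
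\item If $I^{(m)}$ is generated in a single degree, then \eqref{eq.HH} holds for all $r\geqslant 1$.
\item If $I$ is generated in a single degree, then $I^{(hr-h+1)}\subseteq\mm^{(r-1)(h-1)}I^r$ for all $r\gg0$.
\end{enumerate}
\end{corollary}

\begin{proof}
If an ideal $J$ is generated in degree $a$, then every form in $J^r$ of degree at least $ra+j$ lies in $\mm^jJ^r$. For (1), combine \eqref{eq.Dh} with the containment $I^{(r(m+h-1))}\subseteq(I^{(m)})^r$ of \cite{ELS,HoHu}. For (2), combine Theorem \ref{thm.stable} with the containment $I^{(hr-h+1)}\subseteq I^r$ for $r\gg0$, which is \cite[Theorem 1.2]{BHM}.
\end{proof}

In case (ii) the answer is no, even for $r\gg0$ and in characteristic zero.

\begin{theorem}\label{thm.local}
Let $h\geqslant 2$, and let $(T,\mm)$ be the localization of $\kk[x,u,v,y_1,\dots,y_{h-2}]$ at the origin. There is a radical ideal $I\subseteq T$ of pure height $h$ such that
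$$I^{(hr)}\not\subseteq\mm^{r(h-1)}I^r\quad\text{for all }r\geqslant 2.$$
\end{theorem}

\begin{proof}
Put $n=2h$ and choose distinct elements $a_0,\dots,a_n\in\kk$. In the polynomial ring, consider the primes
$$\qq_i=(v-a_iu,\ x-a_i^nu^{n-1},\ y_1,\dots,y_{h-2})$$
of height $h$, and let $J=\qq_0\cap\dots\cap\qq_n$ and $I=JT$. Let $\varphi\colon T\to\kk[x]_{(x)}$ be the map that sends every variable except $x$ to zero.

We claim that $\varphi(I)\subseteq(x^2)$. The proper ideal $J$ is homogeneous when $x$ has weight $n-1$ and the other variables have weight one. If the claim were false, then $J$ would contain an element $x-g$, where $g$ is a form of degree $n-1$ in the other variables. Evaluate this element at the points $(x,u,v,y)=(a_i^n,1,a_i,0)$. We find that the monic polynomial $z^n-g(1,z,0)$, of degree $n$, has the $n+1$ roots $a_0,\dots,a_n$. This is absurd, and the claim follows. Consequently
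$$\varphi\big(\mm^{r(h-1)}I^r\big)\subseteq\big(x^{hr+r}\big).$$

For $0\leqslant i\leqslant n$, define a form of degree $n-1$ in $u$ and $v$ by
$$g_i=\frac1u\Big(v^n-\prod_{j\neq i}(v-a_ju)\Big).$$
For $j\neq i$ we have $g_i(u,a_ju)=a_j^nu^{n-1}$, and so $x-g_i\in\qq_j$. Put $c=\lceil r/2\rceil$. Since $hr+c\leqslant(n+1)c$, there are integers $0\leqslant c_i\leqslant c$ with $c_0+\dots+c_n=hr+c$. For each $j$,
$$F=\prod_{i=0}^n(x-g_i)^{c_i}\in\qq_j^{\,hr+c-c_j}\subseteq\qq_j^{\,hr}.$$
Hence $F\in I^{(hr)}$. However, $\varphi(F)=x^{hr+c}$, and $c<r$ when $r\geqslant 2$. Thus $F\notin\mm^{r(h-1)}I^r$.
\end{proof}

\begin{remark}\label{rmk.open}
The ideal in Theorem \ref{thm.local} is weighted homogeneous, but it is not homogeneous for the standard grading. For $h=2$ it shows that the standard grading in \cite[Theorem 1.5]{BHM} cannot be dropped. We have not been able to decide case (i) of Question \ref{q.HH} in general. The method of Section \ref{sec.Demailly} controls the elements of least degree in a Frobenius root, whereas \eqref{eq.HH} also involves the generators of higher degree. We also do not know whether Theorem \ref{thm.stable} holds for all $r\geqslant 1$.
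\end{remark}

\end{document}
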